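\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inj}{inj}

\title{Convex geodesic balls are Darboux balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Etnyre, Komendarczyk and Massot bounded from below the radius of a geodesic
ball in a contact metric $(2n+1)$--manifold that embeds in the standard
contact $\R^{2n+1}$. We give a short proof of a stronger statement: every
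ball of radius less than the convexity radius embeds, by a map preserving the
contact form. The resulting estimate involves only the injectivity radius and
an upper bound for the sectional curvature. The tools are a cross-section of
the Reeb flow, one Lie derivative computation and Moser's method.
\end{abstract}

\maketitle

\section{Introduction}

By Darboux's theorem, a small enough ball in a contact manifold
$(M^{2n+1},\xi)$ is contactomorphic to an open subset of $\R\times\R^{2n}$
with the contact structure defined by
\[
\alpha_\std=dz+\lambda_\std,\qquad
\lambda_\std=\tfrac12\sum_i(x_i\,dy_i-y_i\,dx_i).
\]
Once a Riemannian metric $g$ is given, it makes sense to ask how small the ball
has to be. Following Etnyre, Komendarczyk and Massot \cite{EKM}, let
$\delta_p(\xi,g)$ be the supremum of those $r<\inj(g,p)$ for which the open
geodesic ball $B_p(r)$ admits such a contactomorphism, and call
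$\delta(\xi,g)=\inf_p\delta_p(\xi,g)$ the \emph{Darboux radius}.

Suppose that $(\alpha,g,J)$ is a complete compatible metric structure for $\xi$
with rotation speed $\theta'$ (see Definition~\ref{def:compatible}), and that
$|\sec(g)|\le K$ for some $K>0$. The quantitative Darboux theorem
\cite[Theorem~1.5]{EKM} is the inequality
\begin{equation}\label{eq:EKM}
\delta(\xi,g)\ge\min\left(\frac{\inj(g)}2,\
\frac1{208n^2\max\bigl(\sqrt K,\,\|[J,J]\|,\,\theta'\bigr)}\right),
\end{equation}
where $[J,J]$ denotes the Nijenhuis torsion. In dimension $3$ the same authors
had shown that the Darboux radius is at least the convexity radius
\cite{EKM3}, using holomorphic curves and Eliashberg's classification of tight
contact structures on the ball \cite{Eliashberg}. We prove this better bound in
all dimensions by an elementary argument, and \eqref{eq:EKM} follows.

\subsection{Estimates for the Darboux radius}
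Let $\conv_p(g)$ be the supremum of those $r<\inj(g,p)$ such that all geodesic
spheres about $p$ with radius in $(0,r]$ have positive definite second
fundamental form. The \emph{convexity radius} is $\conv(g)=\inf_p\conv_p(g)$.
A contact embedding is \emph{strict} if it preserves the given contact forms.

\begin{theorem}\label{thm:main}
Let $(\alpha,g,J)$ be a compatible metric structure on a contact manifold
$(M^{2n+1},\xi)$. If $p\in M$ and $0<r<\conv_p(g)$, then $(B_p(r),\alpha)$
embeds strictly in $(\R^{2n+1},\alpha_\std)$. In particular,
\[
\delta(\xi,g)\ge\conv(g).
\]
\end{theorem}

\begin{corollary}\label{cor:curvature}
If moreover $\sec(g)\le K$ for some $K>0$, then
\begin{equation}\label{eq:bound}
\delta(\xi,g)\ge\min\left(\inj(g),\frac{\pi}{2\sqrt K}\right).
\end{equation}
If $\sec(g)\le0$, then $\delta(\xi,g)=\inj(g)$.
\end{corollary}

Each entry of the minimum in \eqref{eq:bound} is at least the corresponding
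entry in \eqref{eq:EKM}, so the corollary contains \eqref{eq:EKM}. It also
contains the refined estimate \cite[Theorem~4.1]{EKM} and the
$3$--dimensional estimate \cite[Theorem~1.7]{EKM}, since the lower bounds given
there are at most $\min\bigl(\inj(g)/2,\pi/(2\sqrt K)\bigr)$.

\begin{remark}
For strict embeddings the radius in Theorem~\ref{thm:main} is sharp. The round
metric on the unit sphere in $\mathbb C^{n+1}$ is compatible with
$\sum(x_i\,dy_i-y_i\,dx_i)$ and has convexity radius $\pi/2$. The Hopf circle
through a unit vector Hermitian orthogonal to $p$ is a closed Reeb orbit at
distance $\pi/2$ from $p$. Since $\alpha_\std$ has no closed Reeb orbit, no ball
of radius greater than $\pi/2$ embeds strictly.
\end{remark}

\begin{remark}
The standard $\R^{2n+1}$ is PS-tight, that is, it contains no bordered
Legendrian open book \cite{MNW,Niederkrueger}. Given this fact,
Theorem~\ref{thm:main} also implies \cite[Theorem~1.1]{EKM}, according to which
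balls of radius less than $\conv(g)$ are PS-tight. We make no other use of
\cite{MNW,Niederkrueger}. The tubes about closed Reeb orbits studied in
\cite[Theorem~1.8]{EKM} are not treated here.
\end{remark}

\subsection{Comparison with earlier methods}
The proof of \eqref{eq:EKM} in \cite{EKM} works with the geodesic disk tangent
to $\xi_p$. Jacobi field estimates, together with formulas for the covariant
derivatives of $J$ and of the Reeb field, show that near $p$ this disk is
transverse to the Reeb field and that $d\alpha$ tames a constant complex
structure on it. An interpolation of Liouville forms then embeds the
contactization of the disk, and a triangle comparison finds a ball inside it.

We keep two ideas from that proof: passing to a transversal, and comparing
symplectic forms that tame a common almost complex structure. The simplification
comes from using another transversal, made of the point closest to $p$ on each
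Reeb trajectory in the ball. Convexity makes it transverse to the Reeb field,
and its trajectories fill the ball, so the estimates above are not needed. We
show that a function of the distance to $p$ is plurisubharmonic on it. A single
Moser flow then shrinks it into a Darboux chart.

Several of the ingredients have precedents. Minimizing along trajectories is
modeled on Kiselman's minimum principle \cite{Kiselman}, and straightening a
Reeb flow without trapped orbits is the flow-box construction of Eliashberg and
Hofer \cite{EH}; see also \cite[Proposition~3.1.1]{BSZ}. Levi forms were
compared with Hessians by Greene and Wu \cite{GW} on K\"ahler manifolds, and in
\cite[Proposition~3.2]{EKM} on symplectizations. Moser's method with the squared
distance as a potential is the basis of McDuff's theorem that complete simply
connected K\"ahler manifolds of non-positive curvature are symplectically
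standard \cite{McDuff}, and of its extension to almost K\"ahler manifolds by
Cristofaro-Gardiner \cite{CG}. The appendix of \cite{CG} computes the Levi form
as a Lie derivative along the gradient, and Lemma~\ref{lem:levi} is a contact
counterpart of that computation. These symplectic theorems do not apply directly
to the space of Reeb trajectories, because the Reeb flow need not preserve $g$
or $J$. Finally, Proposition~\ref{prop:shrink} is a variant of arguments of
Eliashberg and Gromov \cite{EG} (see also \cite[Chapter~11]{CE}), and the
monotonicity of the Moser flow in its proof has an analogue in
\cite[Section~4]{HS}. None of these results is assumed below.

\subsection{Outline}
Section~\ref{sec:metrics} recalls compatible metrics and establishes the two
identities we need. Section~\ref{sec:darboux} reduces Theorem~\ref{thm:main} to
three propositions, whose proofs occupy Subsections~\ref{ss:section}
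to~\ref{ss:shrink}. Beyond basic differential geometry, we quote only the local
symplectic Darboux theorem and, for Corollary~\ref{cor:curvature}, the Hessian
comparison theorem.

\section{Compatible metrics}\label{sec:metrics}

Given a contact form $\alpha$ for $\xi$ with Reeb field $R$, we write
$u^\xi=u-\alpha(u)R$ for the projection of a vector $u$ to $\xi$.

\begin{definition}[{\cite[Definition~2.7]{EKM}}]\label{def:compatible}
A \emph{compatible metric structure} $(\alpha,g,J)$ consists of a contact form
$\alpha$ for $\xi$, a complex structure $J$ on $\xi$ compatible with $d\alpha$,
and the metric
\[
g(u,v)=\frac1{\theta'}\,d\alpha(u,Jv^\xi)+\alpha(u)\alpha(v),
\]
where $\theta'$ is a positive constant, the \emph{rotation speed}.
\end{definition}

Put $\omega=d\alpha/\theta'$. The definition shows that $|R|=1$, that
$\alpha=g(R,\cdot)$, that $J$ is an isometry of $\xi$, and that
$\omega(u,v)=g(Ju^\xi,v)$. Hence, for all $u,v\in T_xM$,
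\begin{equation}\label{eq:square}
|v^\xi-Ju^\xi|^2=|u|^2+|v|^2-\alpha(u)^2-\alpha(v)^2-2\omega(u,v).
\end{equation}
Our first identity is the well-known fact that Reeb trajectories are geodesics.

\begin{lemma}\label{lem:geodesic}
We have $\nabla_RR=0$. Consequently $R(Rf)=\nabla^2f(R,R)$ for every smooth
function $f$.
\end{lemma}

\begin{proof}
For every vector $v$ we have
$0=d\alpha(R,v)=g(\nabla_RR,v)-g(\nabla_vR,R)$, and the last term vanishes
because $|R|=1$.
\end{proof}

The second is obtained by differentiating \eqref{eq:square} at a minimum.

\begin{lemma}\label{lem:levi}
Let $f$ be a smooth function on an open subset of $M$, and define a $1$--form
by $\beta(w)=-df(Jw^\xi)$. If $u,v\in T_xM$ lie in the kernel of $d(Rf)$ and
$v^\xi=Ju^\xi$, then
\[
d\beta(u,v)=\nabla^2f(u,u)+\nabla^2f(v,v)
-\theta'\bigl(\alpha(u)\beta(u)+\alpha(v)\beta(v)\bigr).
\]
\end{lemma}

\begin{proof}
Let $X=\nabla f$. Then $\alpha(X)=Rf$, and $\iota_X\omega=\beta$ because
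$\omega(X,w)=-g(Jw^\xi,X)$. Therefore
\[
\Lie_Xg=2\nabla^2f,\qquad
\Lie_X\alpha=\theta'\beta+d(Rf),\qquad
\Lie_X\omega=d\beta.
\]
Push $u$ and $v$ forward by the local flow of $X$ and substitute the resulting
vectors in \eqref{eq:square}. The left side is a non-negative function of time
vanishing at time $0$, so its derivative there is zero. Differentiating the
right side, we get
\[
0=2\nabla^2f(u,u)+2\nabla^2f(v,v)-2\theta'\alpha(u)\beta(u)
-2\theta'\alpha(v)\beta(v)-2\,d\beta(u,v).\qedhere
\]
\end{proof}

\section{A Darboux theorem for convex balls}\label{sec:darboux}

Fix $p\in M$ and let $\rho$ be the distance to $p$. We begin by deducing the
curvature estimate from the theorem.

\begin{proof}[Proof of Corollary~\ref{cor:curvature}]
If $\sec(g)\le K$ with $K>0$, the Hessian comparison theorem
\cite[Theorem~11.7]{Lee} gives
\[
\nabla^2\rho\ge\sqrt K\cot(\sqrt K\rho)\,(g-d\rho\otimes d\rho)
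\]
wherever $0<\rho<\min\bigl(\inj(g,p),\pi/\sqrt K\bigr)$. The second fundamental
form of a geodesic sphere about $p$ is the restriction of $\nabla^2\rho$. Thus
$\conv_p(g)\ge\min\bigl(\inj(g,p),\pi/(2\sqrt K)\bigr)$, and
Theorem~\ref{thm:main} yields \eqref{eq:bound}. If $\sec(g)\le0$, let $K\to0$
and recall that $\delta(\xi,g)\le\inj(g)$ by definition.
\end{proof}

We turn to Theorem~\ref{thm:main}. Choose $r'$ with $r<r'<\conv_p(g)$ and set
\[
\Omega=B_p(r'),\qquad f=\tfrac12\rho^2,\qquad c=\tfrac12r^2,\qquad
B=B_p(r)=\{f<c\}.
\]
The function $f$ is smooth near the compact ball $\overline\Omega$, and $p$ is
its only critical point there. Its Hessian equals $g$ at $p$ and
$d\rho\otimes d\rho+\rho\nabla^2\rho$ elsewhere, so it is positive definite on
$\overline\Omega$. Hence there is a constant $m>0$ such that
\begin{equation}\label{eq:convex}
\nabla^2f\ge m\,g\quad\text{on }\Omega.
\end{equation}
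Our transversal is
\[
\Sigma=\{x\in\Omega:(Rf)(x)=0\},
\]
and we put $S=\Sigma\cap B$. The argument has three steps.

\smallskip
\noindent\textbf{Step I.} Embed $B$ in the contactization of $S$.\\
\textbf{Step II.} Find a plurisubharmonic function on $\Sigma$ with one critical
point.\\
\textbf{Step III.} Use this function to embed $S$ symplectically in $\R^{2n}$.
\smallskip

Each step is the subject of one proposition.

\begin{proposition}[proved in Section~\ref{ss:section}]\label{prop:section}
The set $\Sigma$ is a smooth hypersurface transverse to $R$, and $p$ is the only
critical point of $f|_\Sigma$. The open subset $S\subset\Sigma$ is contractible,
and $(B,\alpha)$ embeds strictly in $(\R\times S,\,dz+\alpha|_S)$.
\end{proposition}

By transversality, $u\mapsto u^\xi$ is an isomorphism from $T\Sigma$ to
$\xi|_\Sigma$. We can therefore define an almost complex structure $I$ on
$\Sigma$ by
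\[
(Iu)^\xi=Ju^\xi.
\]
A $2$--form \emph{tames} $I$ if it is positive on $(u,Iu)$ for all $u\ne0$; such
a form is non-degenerate. For instance $d\alpha|_\Sigma$ tames $I$, since
$d\alpha(u,Iu)=\theta'|u^\xi|^2$. A function $F$ is \emph{$I$--convex}, or
strictly plurisubharmonic, if $-d(dF\circ I)$ tames $I$.

\begin{proposition}[proved in Section~\ref{ss:convex}]\label{prop:convex}
For $C=(\theta')^2/(2m)$, the function $F=e^{Cf}|_\Sigma$ is $I$--convex.
\end{proposition}

The last step involves neither the metric nor the contact structure. We write
$\omega_\std=d\lambda_\std$.

\begin{proposition}[proved in Section~\ref{ss:shrink}]\label{prop:shrink}
Let $(\Sigma,\omega_0)$ be any symplectic $2n$--manifold without boundary, $I$
an almost complex structure tamed by $\omega_0$, and $F$ an $I$--convex function
with exactly one critical point $p$. If $\{F\le b\}$ is compact, then
$(\{F<b\},\omega_0)$ embeds symplectically in $(\R^{2n},\omega_\std)$.
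\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:section} and~\ref{prop:convex}, the function
$F=e^{Cf}|_\Sigma$ is $I$--convex and has $p$ as its only critical point. For
$b=e^{Cc}$, the set $\{F\le b\}=\Sigma\cap\overline B$ is compact and
$\{F<b\}=S$. Proposition~\ref{prop:shrink} provides an embedding
$j\colon S\to\R^{2n}$ with $j^*\omega_\std=d\alpha|_S$. As $S$ is contractible,
$\alpha|_S-j^*\lambda_\std=dh$ for some function $h$. The embedding
\[
\R\times S\to\R\times\R^{2n},\qquad(z,y)\mapsto\bigl(z+h(y),\,j(y)\bigr)
\]
pulls $\alpha_\std$ back to $dz+\alpha|_S$. It remains to compose it with the
embedding of $B$ given by Proposition~\ref{prop:section}.
\end{proof}

\subsection{From balls to contactizations}\label{ss:section}
Here we use only that $f$ is strictly convex along Reeb trajectories.

\begin{proof}[Proof of Proposition~\ref{prop:section}]
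Lemma~\ref{lem:geodesic} and \eqref{eq:convex} give $R(Rf)\ge m$. So the zero
set $\Sigma$ of $Rf$ is a smooth hypersurface transverse to $R$, and it contains
$p$. At a critical point of $f|_\Sigma$ the differential $df$ vanishes both on
$T\Sigma$ and on $R$. Such a point is critical for $f$, hence equal to $p$.

Let $\gamma\colon(t_-,t_+)\to B$ be a maximal trajectory of $R|_B$ and put
$k=f\circ\gamma$. Since $k''\ge m$ and $k<c$, both $t_-$ and $t_+$ are finite.
Since $\overline B$ is compact, $\gamma$ extends to $[t_-,t_+]$, and maximality
forces $k(t_-)=k(t_+)=c$. By Rolle's theorem the strictly increasing function
$k'$ has exactly one zero. In other words, $\gamma$ meets $S$ at exactly one
time.

Let $\Phi_z$ be the local flow of $R|_B$, and let $O\subset\R\times S$ be the
open set of pairs $(z,y)$ for which $\Phi_z(y)$ is defined. We have just shown
that
\[
\Phi\colon O\to B,\qquad(z,y)\mapsto\Phi_z(y)
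\]
is bijective. It is a local diffeomorphism because $R$ is transverse to $S$, so
it is a diffeomorphism. From $\alpha(R)=1$ and $\Lie_R\alpha=0$ we get
$\Phi^*\alpha=dz+\alpha|_S$, and $\Phi^{-1}$ is the required embedding. Finally,
$\Phi_z(y)\mapsto y$ is a retraction of the ball $B$ onto $S$, so $S$ is
contractible.
\end{proof}

\subsection{Convexity on the transversal}\label{ss:convex}
The role of the exponential is to absorb the terms containing $\theta'$ in
Lemma~\ref{lem:levi}.

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Let $\beta$ be as in Lemma~\ref{lem:levi}. At points of $\Sigma$ we have
$df(R)=0$, so $df(w)=df(w^\xi)$ for every vector $w$. It follows that
$\beta=-df\circ I$ on $T\Sigma$. Thus, as forms on $\Sigma$,
\[
-dF\circ I=Ce^{Cf}\beta,\qquad
-d(dF\circ I)=Ce^{Cf}\,(d\beta+C\,df\wedge\beta).
\]
Take a non-zero $u\in T\Sigma$ and put $v=Iu$. Then $df(u)=\beta(v)$ and
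$df(v)=-\beta(u)$, whence
\[
(df\wedge\beta)(u,v)=\beta(u)^2+\beta(v)^2.
\]
Lemma~\ref{lem:levi} applies to $u$ and $v$ because $T\Sigma=\ker d(Rf)$.
Together with \eqref{eq:convex}, it gives
\[
(d\beta+C\,df\wedge\beta)(u,v)\ge
\sum_{w=u,v}\bigl(m|w|^2-\theta'\alpha(w)\beta(w)+C\beta(w)^2\bigr).
\]
Since $|\alpha(w)|\le|w|$, our choice of $C$ ensures that
$\theta'\alpha(w)\beta(w)\le\frac m2|w|^2+C\beta(w)^2$. The sum is therefore at
least $\frac m2(|u|^2+|v|^2)>0$.
\end{proof}

\subsection{Shrinking into a Darboux chart}\label{ss:shrink}
We deform $\omega_0$ towards $-d(dF\circ I)$ and rescale it at the same time.
The rate is chosen so that the Moser flow decreases $F$.

\begin{proof}[Proof of Proposition~\ref{prop:shrink}]
We may assume that $W=\{F\le b\}$ is non-empty. Then $F$ attains a global
minimum, and it can do so only at $p$. After adding a constant to $F$ and $b$,
we have $F(p)=0$ and $F>0$ elsewhere. Set
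\[
\lambda=-dF\circ I,\qquad\omega_1=d\lambda,\qquad
\omega_s=(1-s)\omega_0+s\omega_1\quad(0\le s\le1).
\]
Each $\omega_s$ is closed and tames $I$, so it is symplectic.

We first note that $p$ has an open neighborhood $U$ such that $(U,\omega_s)$
embeds symplectically in $\R^{2n}$ for every $s\in[0,1]$. Indeed, near $p$ write
$\omega_1-\omega_0=d\sigma$ with $\sigma_p=0$, and define $V_s$ by
$\iota_{V_s}\omega_s=-\sigma$. This time-dependent vector field vanishes at $p$.
By compactness of $[0,1]$, its flows $\eta_s$ from time $s$ to time $1$ are all
defined on one neighborhood $U$ of $p$ and map it into a fixed Darboux chart for
$\omega_1$. Since $\partial_s\omega_s+\Lie_{V_s}\omega_s=0$, we have
$\eta_s^*\omega_1=\omega_s$, as needed.

Now define $Z_s$ on $\Sigma$ by $\iota_{Z_s}\omega_s=\lambda$. It vanishes only
at $p$, and so
\begin{equation}\label{eq:descent}
dF(Z_s)=\lambda(IZ_s)=\omega_s(Z_s,IZ_s)>0
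\quad\text{on }\Sigma\setminus\{p\}.
\end{equation}
Put $s(t)=1-e^{-t}$, and let $\psi_t$ be the flow of the time-dependent vector
field $-Z_{s(t)}$ with $\psi_0=\mathrm{id}$. By \eqref{eq:descent}, $F$ does not
increase along this flow. A trajectory starting in the compact set $W$ therefore
stays in $W$ and exists for all $t\ge0$. We have
$\frac d{dt}\omega_{s(t)}=\omega_1-\omega_{s(t)}$ and
$\Lie_{Z_s}\omega_s=\omega_1$. Hence
$\frac d{dt}\bigl(\psi_t^*\omega_{s(t)}\bigr)=-\psi_t^*\omega_{s(t)}$, that is,
\begin{equation}\label{eq:scale}
\psi_t^*\omega_{s(t)}=e^{-t}\omega_0\quad\text{on }\{F<b\}.
\end{equation}

As $F$ is positive on the compact set $W\setminus U$, there is an
$\varepsilon>0$ with $W\cap\{F<\varepsilon\}\subset U$. By \eqref{eq:descent}
and compactness, there is a $\kappa>0$ such that $dF(Z_s)\ge\kappa$ on
$W\cap\{F\ge\varepsilon\}$ for all $s\in[0,1]$. Fix $T>b/\kappa$. Every
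trajectory starting in $W$ enters $\{F<\varepsilon\}$ before time $T$ and then
remains there, so $\psi_T(W)\subset U$.

Let $\chi\colon(U,\omega_{s(T)})\to(\R^{2n},\omega_\std)$ be a symplectic
embedding. By \eqref{eq:scale}, the embedding $j=e^{T/2}\,(\chi\circ\psi_T)$ of
$\{F<b\}$ in $\R^{2n}$ satisfies
\[
j^*\omega_\std=e^{T}\psi_T^*\omega_{s(T)}=\omega_0.\qedhere
\]
\end{proof}

\end{document}
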